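\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\def\N{{\mathbb N}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\O{\mathcal{O}}
\def\J{\mathcal{J}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\fa{\mathfrak{a}}
\def\B{\mathbf{B}}
\def\D{\Delta}
\def\G{\Gamma}
\def\rat{\dashrightarrow}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\val}{val}
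\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Birationally rigid complete intersections of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth Fano complete intersection of index one and dimension at least $150$ is birationally superrigid, whatever its codimension. For complete intersections in projective space, this settles a conjecture of Pukhlikov up to finitely many deformation families. The proof uses the minimal model program to amplify a maximal singularity until it contradicts Nadel's vanishing theorem.
\end{abstract}

\maketitle

\section{Introduction}

A Fano manifold of Picard number one is birationally superrigid if its only birational maps to Mori fiber spaces are isomorphisms. Smooth complete intersections $X \subset \P^{n+r}$ of $r$ hypersurfaces of degrees $d_i \ge 2$ are the basic test case for this property. Linear projections show that it fails when the Fano index of $X$ is larger than one. The index is one when $\sum (d_i-1) = n$. Thus in dimension $n$ there is one family to consider for each partition of $n$, from hypersurfaces of degree $n+1$ to intersections of $n$ quadrics.

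De Fernex \cite{dF} proved that all smooth members of the first of these families are birationally superrigid for $n \ge 3$. According to a conjecture of Pukhlikov \cite[Conjecture~1]{Pu3}, the same should hold in every family once $n \ge 5$. Our main result is the following.

\begin{thmA}
For $n \ge 150$, every smooth complex Fano complete intersection $X \subset \P^{n+r}$ of dimension $n$ and index one is birationally superrigid.
\end{thmA}

In particular, any such $X$ is nonrational and satisfies $\Bir(X) = \Aut(X)$. No condition is imposed on $r$, on the degrees, or on the equations. We do not obtain the whole conjectured range: the theorem says nothing about the finitely many families with $5 \le n \le 149$.

The subject began with the theorem of Iskovskikh and Manin on quartic threefolds \cite{IM}. The case of hypersurfaces was completed in \cite{dF}, after work that includes \cite{Pu1,dFEM1}; see \cite{Ko3} for the history. In higher codimension, Pukhlikov \cite{Pu2,Pu3,Pu4} proved that the \emph{general} member of each family of dimension $n \ge 12$ is birationally superrigid, except for the three infinite series of multidegrees
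$$
(2,\dots,2), \qquad (2,\dots,2,3), \qquad (2,\dots,2,4),
$$
which were left open (see also \cite{EP}). For \emph{all} smooth members, Suzuki \cite{Su} extended the method of \cite{dF} under restrictions on the degrees, and Zhuang \cite{Zh} proved superrigidity whenever $n \ge 10r$. Theorem~A replaces Zhuang's condition by a bound that does not depend on $r$. It covers the three series above, where even the general member was not known to be superrigid.

\medskip

We use the method of maximal singularities. If $X$ is not superrigid, then a movable linear system on $X$ yields a $\Q$-divisor $D \sim_\Q -K_X$ such that $(X,D)$ is not canonical. In \cite{Zh}, multiplicity bounds show that $(X,2D)$ is log canonical away from a set of dimension less than $2r$. One cuts this set down to points, and compares the colength of a multiplier ideal with the number of sections of an adjoint line bundle.

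When $r$ is close to $n$ the multiplicity bounds say nothing. A vanishing theorem for conormal line bundles provides a substitute: the set in question has dimension at most $n/2$. This is not enough, however. On an intersection of quadrics cut by $n/2$ hyperplanes, the colength one gets is roughly $4^{n/2}$, while there are roughly $8^{n/2}$ sections. One would like to use a higher multiple of $D$, but then the pair may fail to be log canonical in codimension two.

The key technical result of the paper gives another way of worsening the singularities. We say that a $\Q$-divisor on $X$ has \emph{degree} $\lambda$ if it is $\Q$-linearly equivalent to $\lambda$ times the hyperplane class. We write $a_E(X,\D)$ for log-discrepancies, and $\Nklt(X,\D)$ for the locus where a pair is not Kawamata log-terminal.

\begin{thmB}
Let $X$ be a smooth Fano complete intersection of dimension $n \ge 3$, and let $\D$ be an effective $\Q$-divisor of degree $\lambda$ with $\dim\Nklt(X,\D) \le n/2$. Let $k$ be a positive integer and $t$ a positive rational number such that
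$$
\lambda' := \lambda + t(\lambda+k) < k+1.
$$
Then there is an effective $\Q$-divisor $\D'$ of degree $\lambda'$ such that $\dim\Nklt(X,\D') \le n/2$ and
$$
a_E(X,\D') \le (1+t)\,a_E(X,\D)
$$
for every prime divisor $E$ over $X$.
\end{thmB}

When the theorem is applied repeatedly, a negative log-discrepancy grows in absolute value like the square root of the degree, while the non-klt locus stays small. By the time the degree reaches $0.32\,n$, Zhuang's comparison gives a contradiction.

This argument works in every index. It gives an asymptotically sharp lower bound for log canonical thresholds on all smooth Fano complete intersections (Theorem~\ref{thm:bound}), and a version of Theorem~A in higher index (Theorem~\ref{thm:rigidity}).

\medskip

Section~2 fixes the terminology. Sections~3 and~4 bound the canonical class of a subvariety of $X$ in terms of its codimension, and Theorem~B is deduced in Section~5. In Section~6 we reduce Theorem~A to the bound on log canonical thresholds, which is proved in the last two sections.

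\medskip

All varieties are irreducible and defined over $\C$. Throughout the paper, $X \subset \P^{n+r}$ is a smooth Fano complete intersection of dimension $n \ge 3$ and multidegree $(d_1,\dots,d_r)$. We denote by $H$ the hyperplane class and its pullback to any variety mapping to $X$. Thus
$$
K_X \sim -\iota H, \qquad \iota = n+1-\sum(d_i-1) \ge 1,
$$
where $\iota$ is the index of $X$.

\section{Pairs, subadjunction, and dlt models}

We follow \cite{KM} for singularities of pairs and \cite{Laz} for multiplier ideals. A \emph{pair} $(Y,B)$ consists of a normal variety and an effective $\Q$-divisor such that $K_Y+B$ is $\Q$-Cartier. A prime divisor $E$ over $Y$ has a valuation $\val_E$ and a log-discrepancy $a_E(Y,B)$. If $Y$ is smooth, we set $a_E(Y) = a_E(Y,0)$. In this case $a_E(Y,B) = a_E(Y) - \val_E(B)$, and $a_E(Y)$ is at least the codimension of the center of $E$. The \emph{log canonical threshold} of a proper closed subscheme $Z$ of a smooth variety $Y$, or of its ideal, is
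$$
\lct(Y,Z) = \inf_E \frac{a_E(Y)}{\val_E(Z)}.
$$

The closed set $\Nklt(Y,B)$ is the union of the centers of the divisors $E$ with $a_E(Y,B) \le 0$, and the pair is \emph{klt} if this set is empty. A subvariety $W$ is a \emph{log canonical center} of $(Y,B)$ if the pair is log canonical at the generic point of $W$, and $W$ is the center of a divisor of log-discrepancy zero. Nothing is required at the other points of $W$.

\begin{lem}\label{lem:basic}
Let $(Y,B)$ be a pair.
\begin{enumerate}
\item[(i)] If $D$ is a general member of a linear system of Cartier divisors with base locus $Z$, and $0 \le t < 1$, then $\Nklt(Y,B+tD) \subseteq \Nklt(Y,B) \cup Z$.
\item[(ii)] If $(Y,B)$ is klt and $D$ is an effective $\Q$-Cartier $\Q$-divisor, then each irreducible component $W$ of $\Nklt(Y,B+D)$ is a log canonical center of $(Y,B+tD)$ for some rational $t \in (0,1]$.
\end{enumerate}
\end{lem}

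\begin{proof}
Part (i) is Bertini's theorem on a log-resolution; see \cite[Theorem~4.8]{Ko1}. For (ii), let $t$ be the log canonical threshold of $D$ with respect to $(Y,B)$ at the generic point of $W$. The center of a divisor computing it contains $W$ and lies in $\Nklt(Y,B+D)$, so it equals $W$.
\end{proof}

We need Kawamata's subadjunction theorem \cite{Ka2} in the following form.

\begin{thm}[\cite{Ka2,FH}]\label{thm:subadj}
Let $W$ be a log canonical center of a projective pair $(Y,B)$, and let $\nu\colon W^\nu \to Y$ be its normalization. For every ample $\Q$-divisor $A$ on $Y$ there is an effective $\Q$-divisor $\Theta$ on $W^\nu$ such that
$$
\nu^*(K_Y+B+A) \sim_\Q K_{W^\nu} + \Theta.
$$
\end{thm}

Indeed, by \cite[Theorem~1.2]{FH}, the class $\nu^*(K_Y+B) - K_{W^\nu}$ is the sum of an effective $\Q$-divisor and the push-forward of a nef $\Q$-divisor on a resolution. The nef divisor becomes big after adding the pullback of $A$.

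The next statement is a consequence of Hacon's theorem on dlt models.

\begin{prop}\label{prop:dlt}
Let $\D$ be an effective $\Q$-divisor on $X$ with coefficients less than one. There is a projective birational morphism $f\colon Y \to X$, which is an isomorphism over $X \smallsetminus \Nklt(X,\D)$, such that $Y$ is $\Q$-factorial, the pair $(Y,B)$ with $B = f_*^{-1}\D$ is klt, and
$$
K_Y + B = f^*(K_X+\D) - \Xi
$$
for an effective $f$-exceptional $\Q$-divisor $\Xi$.
\end{prop}

\begin{proof}
By \cite[Theorem~3.1]{KK}, there is a $\Q$-factorial model $f\colon Y \to X$ whose exceptional divisors $E_i$ satisfy $a_{E_i}(X,\D) \le 0$, and such that $(Y,B+\sum E_i)$ is dlt. Then $(Y,B)$ is klt and $\Xi = \sum (1-a_{E_i}(X,\D))E_i$. Since $X$ is smooth, the exceptional locus of $f$ is the union of the $E_i$, and these map into $\Nklt(X,\D)$.
\end{proof}

Finally, we use the following results of \cite[Corollaries~1.3.3 and~1.4.2]{BCHM}. Let $(Y,\G)$ be a $\Q$-factorial projective klt pair. If $K_Y+\G$ is not pseudo-effective, then some $(K_Y+\G)$-minimal model program ends with a Mori fiber space. If $\G$ and $K_Y+\G$ are big, then some such program ends with a minimal model. On that model the log canonical divisor is semiample, by the base point free theorem.

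\section{Conormal line bundles and log canonical centers}

The following vanishing is the main way in which the equations of $X$ enter the argument. Similar uses of the conormal sequence are classical; compare \cite{Sch,BS}.

\begin{lem}\label{lem:vanishing}
Let $g\colon T \to X$ be a morphism from a smooth projective variety, and let $L$ be a big divisor on $T$. If $c < \dim T$, then
$$
\Hom\big(\O_T(L),\, g^*(\Omega_X^c(c))\big) = 0.
$$
\end{lem}

\begin{proof}
Write $mL \sim A + D$ with $m>0$, $A$ ample and $D$ effective. There is a generically finite surjection $h\colon T' \to T$ from a smooth projective variety such that $h^*D = mD'$ for an effective divisor $D'$. To construct it, take a Bloch--Gieseker cover, then a component of a cyclic cover, and then a resolution \cite[Section~4.1.B]{Laz}. The divisor $h^*L - D'$ is nef and big, and a nonzero map from $\O_T(L)$ to a vector bundle induces a nonzero map from $\O_{T'}(h^*L-D')$ to its pullback. We may therefore assume that $L$ is nef and big.

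Let $V = H^0(\P^{n+r},\O(1))$. By the Euler and conormal sequences, $\cF = \bigoplus \O_X(1-d_i)$ is a subbundle of $V \otimes \O_X$, and $\Omega_X(1)$ is a subbundle of the quotient $\cE$. So it suffices to show that $g^*(\wedge^c\cE)(-L)$ has no nonzero sections. Consider the exact complex of vector bundles
$$
0 \to \Sym^c\cF \to \dots \to \wedge^{c-i}V \otimes \Sym^i\cF \to \dots \to \wedge^c V \otimes \O_X \to \wedge^c\cE \to 0.
$$
After pulling back and twisting by $-L$, the term of index $i$ is a direct sum of line bundles $\O_T(-L-jH)$ with $j \ge 0$. Since $i \le c < \dim T$, its $i$-th cohomology group is zero by the Kawamata--Viehweg vanishing theorem. The assertion follows.
\end{proof}

We will apply the lemma to the determinant of the conormal sheaf of a subvariety. On a singular subvariety this is expressed through the Mather canonical class (cf.\ \cite{dFEI}), whose relevant properties are as follows.

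\begin{lem}\label{lem:mather}
Let $U$ be a normal quasi-projective variety of dimension $n-c$, and let $g\colon U \to X$ be a morphism that is birational onto the closure of its image. There are a projective resolution $p\colon U' \to U$ and a divisor $\widehat K$ on $U'$ with the following properties.
\begin{enumerate}
\item[(i)] The line bundle $\O_{U'}\big((c-\iota)H - \widehat K\big)$ is a subbundle of $(gp)^*(\Omega^c_X(c))$.
\item[(ii)] If $\Theta$ is an effective $\Q$-divisor on $U$ such that $K_U+\Theta$ is $\Q$-Cartier, then $p^*(K_U+\Theta) - \widehat K$ is effective.
\end{enumerate}
\end{lem}

\begin{proof}
On any resolution of $U$, the pullback of $\Omega_X^{n-c}$ maps onto the product of the canonical bundle with a nonzero ideal sheaf. After principalizing this ideal, we obtain a resolution $p$ and a surjection
$$
(gp)^*\Omega_X^{n-c} \to \O_{U'}(\widehat K), \qquad \widehat K = K_{U'} - J,
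$$
where $J$ is an effective divisor. The dual of $\Omega_X^{n-c}$ is $\Omega^c_X(\iota)$, so dualizing and twisting gives (i).

We choose canonical divisors so that $p_*K_{U'} = K_U$. The surjection shows that $\widehat K$ is $p$-nef. Hence, if $R = p^*(K_U+\Theta) - \widehat K$, then $-R$ is $p$-nef and $p_*R = \Theta + p_*J$ is effective. The negativity lemma \cite[Lemma~3.39]{KM} gives (ii).
\end{proof}

\begin{prop}\label{prop:centers}
Let $\D$ be an effective $\Q$-divisor of degree $\lambda$ on $X$. If $\Nklt(X,\D)$ has an irreducible component $W$ of codimension $c < n/2$, then $c \le \lambda$.
\end{prop}

\begin{proof}
After decreasing $\D$, we may assume by Lemma~\ref{lem:basic}(ii) that $W$ is a log canonical center. Suppose that $\lambda + \epsilon < c$ for some rational $\epsilon > 0$. Theorem~\ref{thm:subadj} gives an effective $\Q$-divisor $\Theta$ on $U = W^\nu$ with $K_U + \Theta \sim_\Q (\lambda+\epsilon-\iota)H$. In the notation of Lemma~\ref{lem:mather},
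$$
(c-\iota)H - \widehat K \sim_\Q (c-\lambda-\epsilon)H + \big(p^*(K_U+\Theta) - \widehat K\big),
$$
so this divisor is big. Since $\dim U' = n-c > c$, Lemma~\ref{lem:mather}(i) contradicts Lemma~\ref{lem:vanishing}.
\end{proof}

\begin{cor}\label{cor:start}
Let $Z$ be the base scheme of a linear system $\cH \subseteq |\O_X(m)|$, and suppose that $\codim(Z,X) \ge b$ for a positive integer $b$. For every rational $\lambda \in (0,b)$ there is an effective $\Q$-divisor $\D$ of degree $\lambda$ such that $\dim\Nklt(X,\D) \le n/2$ and
$$
\val_E(\D) \ge \frac{\lambda}{m}\val_E(Z)
$$
for every prime divisor $E$ over $X$.
\end{cor}

\begin{proof}
Take $\D = \frac{\lambda}{mb}(D_1+\dots+D_b)$, where the $D_i \in \cH$ are general. By Lemma~\ref{lem:basic}(i), every component of $\Nklt(X,\D)$ lies in $Z$, and so has codimension greater than $\lambda$. Proposition~\ref{prop:centers} then shows that its codimension is at least $n/2$.
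\end{proof}

\section{Adjoint divisors on subvarieties}

Proposition~\ref{prop:centers} comes from the fact that the anticanonical class of a subvariety of small codimension cannot be too big. We also need to know that the canonical class becomes pseudo-effective after a small twist. For this we apply Lemma~\ref{lem:vanishing} inside a fiber of a Mori fiber space.

\begin{prop}\label{prop:pseff}
Let $W \subset X$ be a subvariety of codimension $c \ge 1$, and let $S \to W$ be a projective resolution. Then $K_S + (c+\iota)H$ is pseudo-effective.
\end{prop}

\begin{proof}
Set $s = c+\iota \ge 2$. The assertion is clear if $\dim S \le 1$, so we assume that $\dim S \ge 2$. Suppose it is false. Then $K_S + (s+\delta)H$ is not pseudo-effective for some rational $\delta \in (0,1)$. Since $H$ is base point free, $(s+\delta)H$ is $\Q$-linearly equivalent to a klt boundary. Hence there is a $(K_S+(s+\delta)H)$-minimal model program $\phi\colon S \rat S'$ ending with a Mori fiber space $\psi\colon S' \to S''$. The divisor $H' = \phi_*H$ is $\Q$-Cartier and big, and therefore $\psi$-ample. It follows that $-(K_{S'}+sH')$ is $\psi$-ample as well.

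We first bound the indeterminacy locus of $S' \rat X$. Let $H_0,\dots,H_s$ be the pullbacks to $S$ of general hyperplanes. They are prime divisors not contracted by $\phi$, and we set $H_i' = \phi_*H_i$. The pair $(S,\delta H_0 + H_1 + \dots + H_s)$ is dlt, and $\phi$ is a minimal model program for it. So
$$
(S',\, \delta H_0' + H_1' + \dots + H_s')
$$
is dlt \cite[Corollary~3.44]{KM}. By \cite[Theorem~4.16]{Ko2}, every component of $H_1' \cap \dots \cap H_s'$ has codimension $s$ and is a log canonical center of $(S',H_1'+\dots+H_s')$. None of them lies in the $\Q$-Cartier divisor $H_0'$, because the pair stays log canonical when $\delta H_0'$ is added. Thus
$$
\Lambda = H_0' \cap \dots \cap H_s'
$$
is empty or has codimension at least $s+1$ in $S'$.

If $\ell_i$ is the linear form defining $H_i$ and $\ell$ is any linear form, then the rational function $\ell/\ell_i$ on $S'$ has no poles outside $H_i'$, since $\phi^{-1}$ contracts no divisors. As $S'$ is normal, the map $S' \rat X$ is therefore a morphism on $U = S' \smallsetminus \Lambda$, and $H$ pulls back to $H'|_U$.

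Let $F$ be a general fiber of $\psi$. It is normal, and $F \cap \Lambda$ is empty or has codimension at least $s+1$ in $F$. We claim that $\dim F \ge s$. Otherwise $F \subset U$, so $H'|_F$ is an ample and base point free Cartier divisor. The intersection of $\dim F - 1$ general members of $\big|H'|_F\big|$ is then a smooth connected curve $C$ in the smooth locus of $F$, and
$$
\deg K_C = \big(K_{S'} + (\dim F-1)H'\big)\cdot C < (\dim F - 1 - s)\,H'\cdot C \le -2,
$$
which is impossible.

Now apply Lemma~\ref{lem:mather} to $U \to X$ with $\Theta = 0$, and let $R = p^*K_U - \widehat K \ge 0$. Let $T_0 \subseteq F$ be a general complete intersection of very ample divisors, of dimension $s$. Then $T_0$ is a projective variety disjoint from $\Lambda$. Since $F$ and $T_0$ are general, $p$ is an isomorphism over the generic point of $T_0$, and this point is not in $p(\Supp R)$. Let $T$ be a projective resolution of the strict transform of $T_0$ in $U'$. We have
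$$
(c-\iota)H - \widehat K \sim_\Q -p^*(K_U + sH'|_U) + 2cH + R.
$$
On $T$, the first summand is nef and big, the second is nef, and the third is effective. Hence the line subbundle of Lemma~\ref{lem:mather}(i) pulls back to a big line subbundle on $T$. Since $\dim T = s > c$, this contradicts Lemma~\ref{lem:vanishing}.
\end{proof}

\begin{rmk}
If $\iota = 1$ and $W$ is swept out by a family of lines, the proposition bounds the dimension of the family by $n-2$. For hypersurfaces, this is a case of the de Jong--Debarre conjecture, recently proved by Yu \cite{Yu}.
\end{rmk}

\section{Stable base loci and log-discrepancies}

We denote by $\B(L)$ the stable base locus of a $\Q$-Cartier $\Q$-divisor $L$. Takayama \cite{Ta} proved uniruledness results for the components of $\B(L)$ when $L$ is a big adjoint divisor. We need a version that keeps track of a polarization. The proof follows the approach of \cite{BBP} through the minimal model program, together with an argument in the spirit of \cite{Ka1}.

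\begin{prop}\label{prop:base}
Let $(Y,B)$ be a $\Q$-factorial projective klt pair, let $M$ be a big and base point free Cartier divisor on $Y$, and let $s$ be a positive integer such that $L = K_Y+B+sM$ is big. If $W$ is an irreducible component of $\B(L)$ and $S \to W$ is a projective resolution, then $K_S + sM|_S$ is not pseudo-effective.
\end{prop}

\begin{proof}
Choose an effective $\G \sim_\Q sM$ such that $(Y,B+\G)$ is klt, and run a minimal model program
$$
Y = Y_0 \rat Y_1 \rat \dots \rat Y_e
$$
for this pair. Let $f_i\colon Y_i \to V_i$ be the birational extremal contraction that starts the step $Y_i \rat Y_{i+1}$. Denote by $B_i$, $M_i$, $L_i$ the push-forwards to $Y_i$. Each $(Y_i,B_i)$ is $\Q$-factorial and klt, and $L_e$ is semiample.

Define open sets by $U_0 = Y$ and $U_{i+1} = U_i \smallsetminus \Exc(f_i)$, where $U_i$ is regarded as an open subset of both $Y$ and $Y_i$. Sufficiently divisible multiples of $L$ and $L_i$ have the same sections, so
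$$
\B(L) \cap U_i = \B(L_i) \cap U_i.
$$
In particular $W \cap U_e = \emptyset$. Let $i$ be the last index for which $W$ meets $U_i$, and let $W_i$ be the closure of $W \cap U_i$ in $Y_i$. Then $W_i$ is a component of $\B(L_i)$ contained in $\Exc(f_i)$. The locus $\Exc(f_i)$ is covered by contracted curves. These are $L_i$-negative, so $\Exc(f_i) \subseteq \B(L_i)$. It follows that $W_i$ is a component of $\Exc(f_i)$. In particular, a general point of $W_i$ lies on a contracted curve contained in $W_i$.

Take a linear system on $V_i$ with base locus $f_i(\Exc(f_i))$, and let $D$ be half the sum of sufficiently many general members. Then $\Nklt(Y_i,B_i+f_i^*D)$ contains $W_i$, and it is contained in $\Exc(f_i)$ by Lemma~\ref{lem:basic}(i). By Lemma~\ref{lem:basic}(ii), after rescaling $D$ we may assume that $W_i$ is a log canonical center of $(Y_i,B_i+f_i^*D)$.

Let $\nu\colon W_i^\nu \to Y_i$ be the normalization of $W_i$. Fix an ample $\Q$-divisor $A$ on $Y_i$ so small that $-(L_i+2A)$ is $f_i$-ample. Theorem~\ref{thm:subadj} gives an effective $\Theta$ such that
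\begin{equation}\label{eq:subadj}
\nu^*(L_i + 2A + f_i^*D) \sim_\Q K_{W_i^\nu} + \nu^*(sM_i + A) + \Theta.
\end{equation}

Suppose that $K_S + sM|_S$ is pseudo-effective. Let $\widetilde Y$ be the normalization of the graph of $Y \rat Y_i$, with projections $\alpha$ to $Y$ and $\beta$ to $Y_i$. Since $M$ is nef, the negativity lemma shows that $\beta^*M_i - \alpha^*M$ is effective. Its support does not meet $U_i$. We may replace $S$ by a higher resolution that maps to the strict transform of $W$ in $\widetilde Y$, and hence birationally to $W_i^\nu$. Then $K_S + sM_i|_S$ is pseudo-effective, and so $K_S + (sM_i+A)|_S$ is big.

Pushing forward to $W_i^\nu$, we find that the right-hand side of \eqref{eq:subadj} is $\Q$-linearly equivalent to an effective divisor. But the left-hand side is negative on the curves contracted by $f_i\nu$, and these pass through a general point of $W_i^\nu$. This is a contradiction.
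\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $\Sigma = \Nklt(X,\D)$. Since $\dim\Sigma \le n/2 < n-1$, the coefficients of $\D$ are less than one. Take $f\colon Y \to X$, $B$ and $\Xi$ as in Proposition~\ref{prop:dlt}, and set
$$
L = K_Y + B + (k+\iota)H \sim_\Q (\lambda+k)H - \Xi.
$$
Since $X$ is smooth, $K_Y + \iota H$ is linearly equivalent to an effective divisor. Thus $L$ is big.

Let $W$ be a component of $\B(L)$ that is not contained in $f^{-1}(\Sigma)$. A projective resolution $S$ of $W$ is also a resolution of $f(W)$. By Proposition~\ref{prop:base}, $K_S + (k+\iota)H$ is not pseudo-effective. Proposition~\ref{prop:pseff} therefore gives
\begin{equation}\label{eq:codim}
\codim(f(W),X) \ge k+1.
\end{equation}

Choose an integer $m > t$ such that $mL$ is Cartier and $|mL|$ has base locus $\B(L)$. Let $mG_Y$ be a general member of $|mL|$, and put
$$
G = f_*G_Y, \qquad \D' = \D + tG.
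$$
Then $G$ has degree $\lambda+k$, so $\D'$ has degree $\lambda'$. Moreover $f^*G = G_Y + \Xi$, because the two sides are $\Q$-linearly equivalent and have the same push-forward. As $(Y,B)$ is klt, every prime divisor $E$ over $X$ satisfies
$$
\val_E(G) \ge \val_E(\Xi) = a_E(Y,B) - a_E(X,\D) > -a_E(X,\D).
$$
Hence $a_E(X,\D') = a_E(X,\D) - t\val_E(G) \le (1+t)\,a_E(X,\D)$.

Finally, Lemma~\ref{lem:basic}(i), applied over $X \smallsetminus \Sigma$, gives $\Nklt(X,\D') \subseteq \Sigma \cup f(\B(L))$. A component of $\Nklt(X,\D')$ of codimension $c < n/2$ cannot lie in $\Sigma$. By \eqref{eq:codim}, it would satisfy $c \ge k+1 > \lambda'$, which Proposition~\ref{prop:centers} excludes. Thus $\dim\Nklt(X,\D') \le n/2$.
\end{proof}

\section{Birational rigidity}

In this section, a Mori fiber space is a $\Q$-factorial terminal projective variety together with an extremal Mori contraction of fiber type. By the Lefschetz theorem, the Picard group of $X$ is generated by $H$, so $X$ is a Mori fiber space over a point.

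\begin{defi}
The variety $X$ is \emph{birationally superrigid} if every birational map from $X$ to a Mori fiber space is an isomorphism.
\end{defi}

The indeterminacy locus of a rational map from $X$ to a projective variety has codimension at least two. Thus Theorem~A is case (i) of the following statement.

\begin{thm}\label{thm:rigidity}
Let $X$ be a smooth Fano complete intersection of dimension $n$ and index $\iota$. Assume that either
\begin{enumerate}
\item[(i)] $\iota = 1$ and $n \ge 150$, or
\item[(ii)] $n \ge 100(\iota+1)^3$.
\end{enumerate}
Then every birational map from $X$ to a Mori fiber space whose indeterminacy locus has codimension at least $\iota+1$ is an isomorphism.
\end{thm}

\begin{rmk}
Statements like (ii) go under the name of conditional birational superrigidity. For complete intersections of fixed codimension, see the appendix to \cite{Zh} by Stibitz and Zhuang. When $\iota \ge 2$, the number $\iota+1$ cannot be lowered, since the blowup of a general linear section of codimension $\iota$ is a Mori fiber space over $\P^{\iota-1}$.
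\end{rmk}

The link between birational maps and singularities is the following classical result.

\begin{prop}[Noether--Fano inequality \cite{IM,Co}; see also \cite{Ko3}]\label{prop:NF}
Let $\phi\colon X \rat X'$ be a birational map to a Mori fiber space that is not an isomorphism. Then there is a very ample linear system on $X'$ whose birational transform $\cH \subseteq |\O_X(m)|$ has the following property. If $Z$ is the base scheme of $\cH$, then
$$
\frac{\iota}{m}\val_E(Z) > a_E(X) - 1
$$
for some prime divisor $E$ over $X$.
\end{prop}

The support of $Z$ is the indeterminacy locus of $\phi$. We will contradict the inequality by means of the next bound, which is independent of the multidegree of $X$.

\begin{thm}\label{thm:bound}
Let $X$ be a smooth Fano complete intersection of dimension $n \ge 150$. Let $Z$ be the base scheme of a linear system in $|\O_X(m)|$, and suppose that $\codim(Z,X) \ge b$ for an integer $b$ with $1 \le b \le n/4$. Then
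$$
\lct(X,Z) \ge \frac{b}{m}\cdot\frac{1}{1+10\sqrt{b/n}}.
$$
If $b = 2$, then we also have $\lct(X,Z) > \dfrac{75}{74\,m}$.
\end{thm}

\begin{rmk}
The $m$-th powers of $b$ general linear forms define a scheme with threshold $b/m$. So for fixed $b$ the first bound is asymptotically sharp as $n \to \infty$.
\end{rmk}

We postpone the proof to the last section, and deduce the rigidity theorem first.

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Suppose that a map as in the statement is not an isomorphism. Take $Z$, $m$ and $E$ as in Proposition~\ref{prop:NF}, and set $b = \iota+1$ and $a = a_E(X)$. The center of $E$ lies in $Z$, so $a \ge b$. Hence
$$
\frac{b}{m}\val_E(Z) > \frac{b}{b-1}(a-1) \ge a.
$$
Apply Corollary~\ref{cor:start} with $\lambda$ close to $b$. The resulting divisor $\D$ satisfies $a_E(X,\D) < 0$, so the center of $E$ has dimension at most $n/2$. Therefore $a \ge n/2$, and
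$$
m\lct(X,Z) \le \frac{ma}{\val_E(Z)} < \frac{\iota a}{a-1} \le \frac{\iota}{1-2/n}.
$$
In case (i) the right-hand side is at most $75/74$, contradicting Theorem~\ref{thm:bound}. In case (ii) we have $10\sqrt{b/n} \le 1/b$, and the same theorem gives
$$
m\lct(X,Z) \ge \frac{b}{1+1/b} = \frac{\iota}{1-1/b^2} \ge \frac{\iota}{1-2/n},
$$
which is again a contradiction.
\end{proof}

\section{Two estimates for the proof of Theorem~\ref{thm:bound}}

The first estimate bounds the colength of an ideal with small threshold. The reduction to counting lattice points comes from \cite{dFEM2}; see also \cite[Lemma~3.4]{Zh} and \cite{Ko3} for counts of this type.

\begin{lem}\label{lem:colength}
Let $P$ be a point of a smooth variety $Y$ of dimension $q$, and let $\fa \subset \O_Y$ be an ideal with zero set $\{P\}$. If $\lct(Y,\fa) < 1/5$, then
$$
\length(\O_Y/\fa) \ge \frac1q\binom{6q}{q}.
$$
\end{lem}

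\begin{proof}
Both invariants depend only on the completion at $P$, so we may take $\fa \subset \C[x_1,\dots,x_q]$. Passing to an initial ideal preserves the colength and, by semicontinuity, does not increase the threshold. Thus we may assume that $\fa$ is monomial.

By \cite{How}, the point $(5,\dots,5)$ lies outside the Newton polyhedron of $\fa$. So there are real numbers $w_i \ge 0$ such that $\sum w_iu_i > 5\sum w_i$ whenever $x^u \in \fa$. Consider the $\binom{6q}{q}$ vectors $u \in \N^q$ with $\sum u_i \le 5q$. For each of them, the average of $\sum w_iu_i$ over the cyclic permutations of $u$ is at most $5\sum w_i$. Hence each cyclic orbit contains the exponent of a monomial that is not in $\fa$. An orbit has at most $q$ elements, and the bound follows.
\end{proof}

The second estimate shows that a linear section of half the dimension does not have that many sections.

\begin{lem}\label{lem:sections}
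Assume that $n \ge 150$. Let $Y \subset X$ be a smooth linear section of dimension $q = \lceil n/2 \rceil$, cut out by $n-q$ hyperplanes, and let $k \le 0.32\,n$ be a positive integer. Then
$$
h^0\big(Y,\O_Y(n-q+k-1)\big) < \frac1q\binom{6q}{q}.
$$
\end{lem}

\begin{proof}
Since $Y$ is a complete intersection,
$$
\sum_{j \ge 0} h^0(\O_Y(j))\,z^j = \frac{\prod_i (1+z+\dots+z^{d_i-1})}{(1-z)^{q+1}}.
$$
As $\sum(d_i-1) \le n$, this series is bounded coefficientwise by $(1+z)^n/(1-z)^{q+1}$. The function $l \mapsto 2^{-l}\binom{l}{q}$ attains its maximum at $l = 2q$, where its value is at most $1/\sqrt{\pi q}$. For $j = n-q+k-1$ we obtain
$$
h^0(\O_Y(j)) \le \sum_{i=0}^{j} \binom ni \binom{j-i+q}{q}
\le \frac{2^{j+q}}{\sqrt{\pi q}}\Big(\frac32\Big)^n
\le \frac{2^{k-1}\,9^q}{\sqrt{\pi q}}.
$$
On the other hand, Stirling's formula gives
$$
\binom{6q}{q} \ge e^{-1/(10q)}\sqrt{\frac{3}{5\pi q}}\,\Big(\frac{6^6}{5^5}\Big)^q \ge \frac{1}{3\sqrt q}\Big(\frac{6^6}{5^5}\Big)^q.
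$$
Now $6^6/(9\cdot 5^5) = 1.65888 > 2^{0.73}$ and $k \le 0.64\,q$. Therefore
$$
\frac{\frac1q\binom{6q}{q}}{h^0(\O_Y(j))} \ge \frac{2\sqrt\pi}{3}\cdot\frac{2^{0.09q}}{q} > \frac{2^{0.09q}}{q}.
$$
The last expression is increasing for $q \ge 75$, and it exceeds one at $q = 75$ because $2^{6.75} > 100$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bound}}

Let $k = \lfloor 0.32\,n \rfloor$. Since $n \ge 150$, we have $k \ge 48$ and $k \ge n/4 \ge b$. Set
$$
\rho = \prod_{i=b}^{k-1}\Big(1+\frac1{2i}\Big).
$$
We will show that
\begin{equation}\label{eq:main}
\lct(X,Z) \ge \frac bm\cdot\frac{1}{1+5/\rho},
\end{equation}
and estimate $\rho$ at the end. Suppose that \eqref{eq:main} fails. Then there is a prime divisor $E$ over $X$ such that
$$
(\mu-1)\rho > 5, \qquad\text{where}\quad \mu = \frac{b\val_E(Z)}{m\,a_E(X)}.
$$

\begin{step}
We begin by amplifying the singularity along $E$. For a rational number $\theta \in (0,1)$, put
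$$
t_i = \frac{\theta}{(1+\theta)\,i}.
$$
As $\theta \to 1$, the number $t_i$ tends to $1/(2i)$. We can therefore fix $\theta$ so that
$$
(\theta\mu-1)\prod_{i=b}^{k-1}(1+t_i) > 5.
$$
Corollary~\ref{cor:start} gives an effective $\Q$-divisor $\D_b$ of degree $\theta b$ such that $\dim\Nklt(X,\D_b) \le n/2$ and
$$
a_E(X,\D_b) \le -(\theta\mu-1)\,a_E(X).
$$

Suppose that $\D_i$ has been constructed, with degree $\theta i$ and $\dim\Nklt(X,\D_i) \le n/2$. Since
$$
\theta i + t_i(\theta i + i) = \theta(i+1) < i+1,
$$
Theorem~B applies to $\D_i$ with the integer $i$ and the number $t_i$. It produces $\D_{i+1}$ of degree $\theta(i+1)$, with $\dim\Nklt(X,\D_{i+1}) \le n/2$ and $a_E(X,\D_{i+1}) \le (1+t_i)\,a_E(X,\D_i)$.

We end with an effective $\Q$-divisor $\D = \D_k$ of degree less than $k$ such that
$$
\dim\Nklt(X,\D) \le n/2 \qquad\text{and}\qquad a_E(X,\D) < -5\,a_E(X).
$$
The second inequality says that $\val_E(\D) > 6\,a_E(X)$. Thus $(X,\frac16\D)$ is not klt at any point of the center of $E$. Fix such a point $P$.
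\end{step}

\begin{step}
We now cut down and apply Nadel vanishing, following \cite{Zh}. Let $q = \lceil n/2 \rceil$, and let $Y$ be the intersection of $X$ with $n-q = \lfloor n/2 \rfloor$ general hyperplanes through $P$. Then $Y$ is a smooth variety of dimension $q$, not contained in the support of $\D$.

Away from $P$ the hyperplanes move freely. Hence, by \cite[Example~9.5.9]{Laz},
$$
\Nklt(Y,\D|_Y) \subseteq \{P\} \cup \big(Y \cap \Nklt(X,\D)\big),
$$
and this set is finite. By the restriction theorem \cite[Theorem~9.5.1]{Laz}, the pair $(Y,\frac16\D|_Y)$ is not klt at $P$. So there is a prime divisor $F$ over $Y$, whose center contains $P$, with $\val_F(\D|_Y) \ge 6\,a_F(Y)$. This center lies in the finite set above, so it equals $P$.

Let $\J = \J(Y,\D|_Y)$ be the multiplier ideal. By its definition,
$$
\val_F(\J) > \val_F(\D|_Y) - a_F(Y) \ge 5\,a_F(Y).
$$
Lemma~\ref{lem:colength}, applied to the primary component of $\J$ at $P$, gives
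$$
\length(\O_Y/\J) \ge \frac1q\binom{6q}{q}.
$$

Let $j = n-q+k-1$. Since $K_Y \sim (n-q-\iota)H$, the divisor
$$
jH - K_Y - \D|_Y \sim_\Q (k - \theta k + \iota - 1)H
$$
is ample. By Nadel's theorem \cite[Theorem~9.4.8]{Laz}, we have $H^1(Y,\J \otimes \O_Y(j)) = 0$. As $\O_Y/\J$ has finite support, it follows that
$$
\length(\O_Y/\J) \le h^0(Y,\O_Y(j)).
$$
This contradicts Lemma~\ref{lem:sections}, and \eqref{eq:main} is proved.
\end{step}

\begin{step}
It remains to estimate $\rho$. Since $(1+\frac1{2i})^2 \ge 1+\frac1i$, we have
$$
\rho^2 \ge \frac kb \ge \frac{n}{4b}.
$$
Hence $5/\rho \le 10\sqrt{b/n}$, and \eqref{eq:main} gives the first bound of the theorem.

Now let $b = 2$. Using $k \ge 48$ and Wallis' inequality $4^{-l}\binom{2l}{l} > \big(\pi(l+\frac12)\big)^{-1/2}$, we get
$$
\rho \ge \prod_{i=2}^{47}\frac{2i+1}{2i} = \frac{64}{4^{48}}\binom{96}{48} > \frac{64}{\sqrt{48.5\,\pi}} > 5.18.
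$$
Then \eqref{eq:main} gives
$$
m\lct(X,Z) > \frac{2}{1+5/5.18} > 1.017 > \frac{75}{74}.
$$
This proves Theorem~\ref{thm:bound}, and with it Theorem~A. \qed
\end{step}

\end{document}
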